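\documentclass[11pt]{amsart}
\usepackage[left=1.2in,right=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hc}{h^\infty_c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Diffusion for all small parameters]{Arnold diffusion for all small values of the perturbation parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $h$ be a convex integrable Hamiltonian with $n\ge3$ degrees of freedom and let $P$ be a typical $C^r$ perturbation, $2\le r\le\infty$. We prove that for every sufficiently small $\epsilon\ne0$ the actions of $h+\epsilon P$ follow any prescribed path on the energy surface. In contrast with the cusp-residual results, no exceptional set of $\epsilon$ is removed. The same holds for typical families with finitely many parameters. The proof rests on a finiteness theorem for minimal orbits under a random potential, valid for all cohomology classes at once.
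\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and the main result}

We consider the Hamiltonian
\begin{equation}\label{H}
H(p,q)=h(p)+\epsilon P(p,q),\qquad (p,q)\in\R^n\times\T^n,\quad n\ge3,
\end{equation}
where $\T^n=\R^n/\Z^n$. The function $h$ is $C^2$, has positive definite Hessian and attains its minimum, say at $p=0$. Arnold \cite{A64,A66} conjectured that in the general case, for sufficiently small $\epsilon$, some orbit joins given neighborhoods of any two unperturbed tori of the same energy.

For $n=3$ and $r\ge6$, Cheng \cite[Theorem 1.2]{C15} obtained a transition chain along a resonant path, across the strong double resonances, for a cusp-residual set of $C^r$ perturbations. This means that $P$ is generic and that $\epsilon$ lies in a residual subset of an interval depending on $P$. The remaining values of $\epsilon$ may accumulate at zero, and nothing is asserted about their measure. We show that there is no need to exclude them, in any dimension.

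Fix $\min h<E_1\le E_2$ and a closed ball $B$ whose interior contains $\{h\le E_2\}$. Let $\mathfrak X^r$ be either $C^r(B\times\T^n)$ or the space of potentials $C^r(\T^n)$. For $\omega\in S^{n-1}$ let $p_E(\omega)$ be the point of $h^{-1}(E)$ where $\partial h$ is a positive multiple of $\omega$. We say that $H$ \emph{$\delta$-shadows} a continuous path $\omega:[0,1]\to S^{n-1}$ at energy $E$ if there are an orbit $(p,q):[0,T]\to H^{-1}(E)$ and an increasing homeomorphism $s:[0,T]\to[0,1]$ such that
$$
|p(t)-p_E(\omega(s(t)))|<\delta,\qquad\forall\ t\in[0,T].
$$
A Borel subset of a Banach space is \emph{prevalent} \cite{HSY} if some compactly supported probability measure gives full measure to each of its translates.

\begin{theo}\label{main}
Let $n\ge3$, $N\ge1$ and $2\le r\le\infty$. There is a residual set $\mathfrak P\subset(\mathfrak X^r)^N$, which is also prevalent if $r<\infty$, with the following property. For each $(P_1,\dots,P_N)\in\mathfrak P$, each continuous path $\omega$ and each $\delta>0$ there is $\epsilon_0>0$ such that
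$$
H=h+\epsilon_1P_1+\dots+\epsilon_NP_N
$$
$\delta$-shadows $\omega$ at energy $E$, for all $\epsilon\in\R^N$ with $0<|\epsilon|\le\epsilon_0$ and all $E\in[E_1,E_2]$.
\end{theo}

The case $N=1$ gives Arnold's conjecture in the smooth convex setting, with ``sufficiently small $\epsilon$'' taken literally.

\begin{cor}\label{dense}
For a residual set of $P\in\mathfrak X^r$ and each $\delta>0$ there is $\epsilon_0>0$ such that, for all $0<|\epsilon|\le\epsilon_0$ and $E\in[E_1,E_2]$, the Hamiltonian \eqref{H} has an orbit which is $\delta$-dense in $H^{-1}(E)$.
\end{cor}

Cusp-residual diffusion was announced by Mather \cite{M03}. It was established by Cheng \cite{C17,C19} for three degrees of freedom and by Kaloshin and Zhang \cite{KZ} for two and a half; see \cite{GM} for a geometric approach. The strongest result we know for general $n$ is that of Cheng and Xue \cite{CX}, which gives orbits visiting prescribed balls for a cusp-residual set in $C^r$, $7\le r\le\infty$. All these theorems remove an exceptional set of $\epsilon$. Theorem \ref{main} removes none. It also applies to all energies at once, holds almost surely, and needs only two derivatives. For $N>1$ it says that there is no cusp inside a typical finite-dimensional space of perturbations.

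The number $\epsilon_0$ still depends on $P_1,\dots,P_N$. We do not prove that diffusion is generic in a whole ball of $\mathfrak X^r$. We do not treat the analytic topology, and we obtain no bound on the diffusion time.

The main new ingredient concerns a Tonelli Lagrangian $L$ on $\T^d$ and an energy $E$. Curves are taken in $\R^d$ and have the action $A(\gamma)=\int(L+E)\,dt$. A function $u:\R^d\to\R$ is \emph{dominated} if the \emph{defect}
$$
A(\gamma)-u(\gamma(b))+u(\gamma(a))
$$
of every curve $\gamma:[a,b]\to\R^d$ is non-negative. A curve is \emph{calibrated} if its compact pieces have zero defect, and \emph{complete} if it is defined on $\R$. We say that $u$ has \emph{class} $c$ if $u-\la c,x\ra$ is $2\Z^d$-periodic; thus we work on the finite covering $\R^d/2\Z^d$. Finitely many complete curves are \emph{independent} if, after projection to $\T^d$, each of them has a point outside the closure of the union of the others. We consider the following property of the system at energy $E$.

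\smallskip
({\bf F}): {\it For each dominated function $u$ of any class, the independent families of complete $u$-calibrated curves have bounded cardinality.}
\smallskip

\begin{theo}\label{finite}
Let $d\ge1$ and $2\le r<\infty$. There are symmetric probability measures $\mu$ on $C^r(\T^d)$, with compact support in an arbitrarily small ball about $0$, such that the following holds. Let $L_\lambda$ be uniformly superlinear Tonelli Lagrangians, where $\lambda$ ranges over a compact subset of a Euclidean space. Assume that $L_\lambda$ is Lipschitz in $\lambda$, uniformly on compact subsets of $T\T^d$. Then, for $\mu$-almost every $V$, all the Lagrangians $L_\lambda+V$ satisfy {\rm({\bf F})} at all energies.
\end{theo}

Bernard and Contreras \cite{BC} proved that generically there are finitely many static classes for every cohomology class. Property ({\bf F}) also bounds the number of minimal heteroclinic orbits, which is the hypothesis of Arnold's mechanism in \cite{Be}. Previously, such non-degeneracy for all classes along a path was derived from the H\"older parametrization of barrier functions of Cheng and Yan \cite{CY}. This requires two-dimensional dynamics, usually a twist map on a normally hyperbolic cylinder, and \cite{CX} asks for a proof of diffusion without twist maps. We keep from \cite{CY} the idea of counting parameters. The H\"older estimate is replaced by two applications of a variant of the isolation lemma of \cite{MVV}. As no cylinder is needed, a single resonance relation suffices in every dimension, and only double resonances have to be crossed.

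In Section 2 we study the averaged system. In Section 3 we construct orbits along a transition chain, by an autonomous variant of Bernard's forcing relation \cite{Be}. In Section 4 we cross the double resonance. As in \cite{M03,KZ}, the chain passes through the flat of the $\alpha$-function. To change channels it uses the cohomology equivalence of \cite{M93,LC}, as in \cite{C15}; the annulus theorem of \cite{C15} is not needed. Both theorems are proved in Section 5.

\section{The dynamics of the averaged system}

\subsection{Calibrated curves}
Let $\alpha$ be Mather's function. We say that $u$ has class $c$ \emph{on $\T^d$} if $u-\la c,x\ra$ is $\Z^d$-periodic. A dominated function is a \emph{backward} (\emph{forward}) \emph{solution} if each point is the end (the start) of a calibrated curve defined on a half-line. The following facts are standard for $C^2$ Tonelli Hamiltonians \cite{Fa,Be}.

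A function is dominated if and only if it is Lipschitz and $H(\partial u,x)\le E$ almost everywhere. Dominated functions of class $c$ exist if and only if $\alpha(c)\le E$. They have complete calibrated curves if and only if $\alpha(c)=E$, and in this case solutions of class $c$ on $\T^d$ exist. Calibrated curves are projections of orbits in $H^{-1}(E)$. Limits of curves whose defects tend to zero are calibrated, and limits of solutions are solutions. The union $\mathcal I(u)$ of the complete calibrated curves is closed. At its points $u$ is uniformly differentiable, and $\partial u$ is a Lipschitz function equal to the momentum of the curve. Two calibrated curves which meet at a point interior to one of them have the same velocity there.

We modify $h$ and $P$ near $\partial B$ and outside $B$, so that $P$ is bounded in $C^2$ and $H$ is Tonelli for small $\epsilon$. At energies in $[E_1,E_2]$ none of the notions above depends on this modification.

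\subsection{Edges of the sublevel sets}
Let $d\in\{1,2\}$ and let
\begin{equation}\label{G}
G(y,x)=\tfrac12\la\bar Qy,y\ra-Z(x),\qquad x\in\T^d,\quad\min Z=0,
\end{equation}
where $\bar Q$ is positive definite. In this subsection we assume that $G$ satisfies ({\bf F}) at all energies, and all classes are classes on $\T^d$. Let $\bar\alpha$ be the $\alpha$-function of $G$ and put $\F_e=\{\bar\alpha\le e\}$ for $e\ge0$.

\begin{defi}
A class $\bar c$ is \emph{locked} in the direction of a primitive vector $\bar k\in\Z^d$ if $\bar\alpha$ is constant on $[\bar c-s\bar k,\bar c+s\bar k]$ for some $s>0$. It is \emph{broken} if $\mathcal I(u)\ne\R^d$ for each function $u$ of class $\bar c$ dominated at energy $\bar\alpha(\bar c)$.
\end{defi}

By compactness the broken classes form an open set. At energy $e$, the infimum of the action over the parametrizations of a curve is its Jacobi length $\int\sqrt{2(e+Z)\la\bar Q^{-1}\dot x,\dot x\ra}\,dt$. We also use this length to measure defects. If $\|m\|_e$ is the least length of a closed curve of homology $m\in\Z^d$, then
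$$
\F_e=\{\bar c:\la\bar c,m\ra\le\|m\|_e,\ \forall\ m\in\Z^d\}.
$$
The zeros of $Z$ are independent constant calibrated curves at energy $0$, so there are finitely many. Hence the Jacobi distance induces the usual topology even for $e=0$, and $\|m\|_0\ge\kappa|m|$ for some $\kappa>0$. It follows that
\begin{equation}\label{center}
0\in\operatorname{int}\F_0,\qquad\text{and each class in $\operatorname{int}\F_0$ is locked.}
\end{equation}

Now let $d=2$. Hedlund \cite{He} proved that $\|jm\|_e=j\|m\|_e$ for $j\ge1$; the case $e=0$ follows by letting $e\downarrow0$. Thus, for primitive $g\in\Z^2$, the face of $\F_e$ with outer normal $g$ is
$$
\E_g(e)=\{\bar c\in\F_e:\la\bar c,g\ra=\|g\|_e\}.
$$

\begin{lem}\label{chord}
Let $j\ge1$ and $\eta<2\|g\|_e$. If a path from $x$ to $x+jg$ has length at most $j\|g\|_e+\eta$, then the distance from $x$ to $x+g$ is at most $\|g\|_e+\eta$.
\end{lem}
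\begin{proof}
Let $j\ge2$. By Hopf's chord theorem \cite{Ho}, a plane path from $x$ to $x+jg$ contains two points differing by $g$. Delete the arc between them and translate the remainder. This gives a path of length at most $(j-1)\|g\|_e+\eta$ from $x$ to $x+(j\pm1)g$. The plus sign is excluded by the bound on $\eta$, and we conclude by induction.
\end{proof}

The next theorem is of the same kind as the results of Bangert \cite{Ba} for $e>0$, and of Cheng \cite{C15} and Yu \cite{Yu} for $e=0$. Here the minima of $Z$ may be multiple and degenerate, as happens in families.

\begin{theo}\label{edge}
Let $e\ge0$ and let $g\in\Z^2$ be primitive.
\begin{enumerate}
\item Each class in $\E_g(e)$ is broken.
\item There is a primitive $g'$ such that $\E_{g'}(e)$ meets $\E_g(e)$ and is not a point. In particular, the interior points of $\E_{g'}(e)$ are locked.
\end{enumerate}
\end{theo}
\begin{proof}
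Let $\bar c\in\E_g(e)$ and let $u$ be dominated of class $\bar c$. A \emph{connection} is a non-constant complete calibrated curve which tends to zeros of $e+Z$ at both ends. In $\T^2$ the calibrated closed orbits and the connections are pairwise disjoint, hence independent. By ({\bf F}) they form, together with the zeros, a compact set $Y$ made of finitely many closed orbits and a finite directed graph. A closed curve of zero defect runs along a closed orbit in $Y$ or along a directed closed walk in the graph. This applies to the shortest closed curves of homology $g$.

(1) Suppose that $\mathcal I(u)=\R^2$. The calibrated curves are then the orbits of a Lipschitz vector field. In the cylinder $\R^2/\Z g$ they cannot cross the translates of a shortest closed curve of homology $g$, so they are bounded. By the Poincar\'e--Bendixson theorem their limit sets consist of zeros, closed orbits and connections, and so project into $Y$. Thus any finite set of orbits outside $Y$ is independent, contrary to ({\bf F}).

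(2) The homology classes of the closed orbits and directed cycles in $Y$ span a finitely generated convex cone. It contains $g$, and $\bar c$ is positive on it away from the origin. Let $g'$ be the primitive vector on an extreme ray. Then $\bar c\in\E_{g'}(e)$. Choose a primitive $\bar k$ which vanishes on $g'$ and is non-positive on the cone.

Let $X\subset Y$ be the union of the shortest closed curves of homology $g'$. We claim that $\bar k$ vanishes on $H_1(X,\Z)$. The closed orbits in $X$ have homology $g'$. Let $\zeta$ be a sum of shortest curves which covers all connections in $X$, and let $z$ be an integral cycle made of these connections. For a large integer $i$ the cycles $i\zeta\pm z$ have non-negative coefficients, so they are sums of directed cycles. Therefore $\pm\la\bar k,[z]\ra\le0$, as claimed.

It follows that the preimage $\tilde X$ of $X$ in the cylinder $\R^2/\Z g'$ has compact isolated components. Take a shortest closed curve $\gamma_0\subset\tilde X$ and a compact neighborhood of its component whose boundary $S$ misses $\tilde X$. Let $\gamma_1$ be a translate of $\gamma_0$ lying entirely above this neighborhood, the height being $\la\bar k,x\ra$.

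Suppose that $\E_{g'}(e)=\{\bar c\}$. For each $s>0$ we have $\bar c\pm s\bar k\notin\F_e$, so there are closed curves of homology $m_\pm$ whose defects are smaller than $\pm s\la\bar k,m_\pm\ra$. Cut their periodic lifts into arcs, each of which changes the height by a fixed large amount. Some of these arcs have defect $O(s)$. After translation we get arcs from $\gamma_0$ to $\gamma_1$ and from $\gamma_1$ to $\gamma_0$ with defect $O(s)$. Close them up along $\gamma_1$ and $\gamma_0$, adding one turn along $\gamma_0$. The resulting closed curve meets $S$ and has defect $O(s)$. Its homology is $jg'$, and $j\ge1$ because its length is at least $\|g'\|_e$. By Lemma \ref{chord} there is $x\in S$ whose distance to $x+g'$ is $\|g'\|_e+O(s)$. Letting $s\to0$ we find a point of $S\cap\tilde X$, a contradiction.
\end{proof}

\subsection{Averaging}
Here $n\ge2$ is allowed. Estimates like the following appear in \cite{BKZ}.

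\begin{lem}\label{apriori}
Let $H=h+\epsilon P$ with $\epsilon>0$ small, $P$ bounded in $C^2$ and $c$ bounded, and let $E=\alpha(c)$. Then $|E-h(c)|\le C\epsilon$. Along a curve calibrated by a dominated function of class $c$, one has $|p-c|\le C\epsilon^{1/4}$ if the duration is at least $1$, and $|p-c|\le C\sqrt\epsilon$ if it is at least $\epsilon^{-1/2}$.
\end{lem}
\begin{proof}
The first bound follows from $|H-h|\le C\epsilon$. Put $\nu=\partial h(c)$. For bounded $v$, the quantity $L(q,v)+E-\la c,v\ra$ differs by $O(\epsilon)$ from a function comparable to $|v-\nu|^2$. Any two points of $\R^n/2\Z^n$ are joined in time $\epsilon^{-1/2}$ by a segment of velocity $\nu+O(\sqrt\epsilon)$. Hence $u-\la c,q\ra$ has oscillation $O(\sqrt\epsilon)$ for each dominated $u$ of class $c$. On a calibrated curve of duration $\tau$ we get $\int|\dot q-\nu|^2\le C(\sqrt\epsilon+\epsilon\tau)$. Take $\tau=1$ or $\tau=\epsilon^{-1/2}$, and use $|\dot p|\le C\epsilon$.
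\end{proof}

Let $\Lambda\subset\Z^n$ be a primitive lattice of rank $d$, and let $\pi:\R^n\to\R^d$ be a matrix whose rows form a basis of $\Lambda$. Given $p_0$, let $[P](x)$ be the average of $P(p_0,\cdot)$ over the fiber of $\pi:\T^n\to\T^d$ above $x$. The \emph{averaged system} is \eqref{G} with
$$
Q=\partial^2h(p_0),\qquad\bar Q=\pi Q\pi^t,\qquad Z=\max[P]-[P].
$$
We call $P$ \emph{non-degenerate} if \eqref{G} satisfies ({\bf F}) at all energies for each $\Lambda$ of rank $1$ or $2$, each $p_0\in B$, and each positive definite matrix in place of $\bar Q$.

Consider a sequence $H_j=h+\epsilon_jP_j$, with $0<\epsilon_j\to0$ and $P_j\to P$ in $C^2$, and classes $c_j\to p_0$. Put $E_j=\alpha_j(c_j)$ and $\nu_j=\partial h(c_j)$. We say that $c_j$ has the \emph{slow limit} $(\Lambda,\bar c)$ if
$$
\frac{\pi\nu_j}{\sqrt{\epsilon_j}}\to\bar Q\bar c,\qquad
\frac{|\la k,\nu_j\ra|}{\sqrt{\epsilon_j}}\to\infty\quad\forall\ k\in\Z^n\setminus\Lambda .
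$$
See \cite{KZ2} for a related limit theorem.

\begin{lem}\label{slow}
Assume that $c_j$ has the slow limit $(\Lambda,\bar c)$. Then
\begin{equation}\label{level}
a_j:=\frac{E_j-h(c_j)}{\epsilon_j}\to\bar\alpha(\bar c)-\tfrac12\la\bar Q\bar c,\bar c\ra+\max[P].
\end{equation}
Let $u_j$ be backward solutions of class $c_j$ on $\T^n$. Along a subsequence there is a function $\bar u$ of class $\bar c$ on $\T^d$, dominated at energy $\bar\alpha(\bar c)$, with the following property. For any complete $u_j$-calibrated curves $q_j$, the curves $s\mapsto\pi q_j(s/\sqrt{\epsilon_j})$ are, modulo $\Z^d$, relatively compact in $C^1_{\rm loc}$, and their limits are $\bar u$-calibrated.
\end{lem}
\begin{proof}
For bounded $I$, the equation $H_j(c_j+\sqrt{\epsilon_j}I,q)=E_j$ gives
\begin{equation}\label{taylor}
\epsilon_j^{-1/2}\la\nu_j,I\ra+\tfrac12\la QI,I\ra+P(p_0,q)=a_j+o(1).
\end{equation}
By Lemma \ref{apriori} the $a_j$ are bounded and the functions $v_j=(u_j-\la c_j,q\ra)/\sqrt{\epsilon_j}$ are equi-Lipschitz. We may assume that $a_j\to a$ and, after adding constants, that $v_j\to v$. Equation \eqref{taylor} holds almost everywhere with $I=\partial v_j$. So the Fourier coefficients satisfy $|\la k,\nu_j\ra\hat v_j(k)|\le C\sqrt{\epsilon_j}$, whence $v=\bar v\circ\pi$. Average \eqref{taylor} over the fibers of $\pi$ and use the convexity of the quadratic term. In the limit, $\bar u=\bar v+\la\bar c,x\ra$ satisfies
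$$
G(\partial\bar u,x)\le e:=a+\tfrac12\la\bar Q\bar c,\bar c\ra-\max[P].
$$

Along $q_j$ use the time $s=\sqrt{\epsilon_j}t$ and put $I_j=(p_j-c_j)/\sqrt{\epsilon_j}$. The $I_j$ are bounded and equi-Lipschitz in $s$, so we may assume that $I_j\to I$ locally uniformly. Since $q_j'=\epsilon_j^{-1/2}\nu_j+QI_j+o(1)$, the translated curves $\pi q_j$ subconverge in $C^1_{\rm loc}$ to a curve $x$ with $x'=\bar Q\bar c+\pi QI$. Calibration and \eqref{taylor} give
$$
\frac d{ds}v_j(q_j)=\la I_j,q_j'\ra=a_j-P(p_0,q_j)+\tfrac12\la QI_j,I_j\ra+o(1).
$$
For $k\notin\Lambda$, integration by parts shows that $\int e^{2\pi i\la k,q_j\ra}ds\to0$ on bounded intervals. Hence $\int P(p_0,q_j)\,ds\to\int[P](x)\,ds$. Moreover $\la QI,I\ra\ge\la\bar Q^{-1}\pi QI,\pi QI\ra$. Therefore
$$
\frac d{ds}\bar u(x)\ge\tfrac12\la\bar Q^{-1}x',x'\ra+Z(x)+e,
$$
and $x$ is calibrated. As a complete calibrated curve exists, $e=\bar\alpha(\bar c)$. This determines $a$ and proves \eqref{level}.
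\end{proof}

\section{Generalized transition chain}

In this section $H$ is a Tonelli Hamiltonian which satisfies ({\bf F}) at energy $E$, and $H(0,q)<E$ for all $q$. The least action $\Phi(x,y)$ of the curves from $x$ to $y$ is then comparable to $|x-y|$. It is attained by orbits of energy $E$, which we call \emph{geodesics}. For $c\in\alpha^{-1}(E)$ the Peierls barrier, lifted to $\R^n$, is
$$
\hc(x,y)=\liminf_{m\in2\Z^n,\ |m|\to\infty}\big(\Phi(x,y+m)-\la c,m\ra\big).
$$
The Aubry set $\cA(c)=\{x:\hc(x,x)=0\}$ is $\Z^n$-invariant. The relation $\hc(x,y)+\hc(y,x)=0$ divides it into \emph{static classes}, which are $2\Z^n$-invariant. The Ma\~n\'e set $\cN(c)$ is the union of the complete curves calibrated by some dominated function of class $c$. This set of curves is upper semi-continuous in $c$.

We recall some further facts \cite{Fa,Be}. The barrier satisfies the triangle inequality. A dominated $u$ of class $c$ satisfies $u(y)-u(x)\le\hc(x,y)$. The functions $\hc(x,\cdot)$ and $-\hc(\cdot,y)$ are backward and forward solutions of class $c$. If $u$ and $w$ are any backward and forward solutions of class $c$, then
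\begin{equation}\label{rep}
u(y)=\min_{z\in\cA(c)}\big(u(z)+\hc(z,y)\big),\qquad w(x)=\max_{z\in\cA(c)}\big(w(z)-\hc(x,z)\big),
\end{equation}
and each minimum point of $u-w$ lies on a complete curve calibrated by both. The Aubry set is filled by complete curves calibrated by all dominated functions of class $c$. Any other curve of $\cN(c)$ is \emph{heteroclinic}: it misses $\cA(c)$ and goes from a static class $\cS$ to a different class $\cS'$. For $z\in\cS$ and $z'\in\cS'$, it is calibrated by $\hc(z,\cdot)$, and its points lie in
$$
Y(\cS,\cS')=\{x:\hc(z,x)+\hc(x,z')=\hc(z,z')\}.
$$
We write $u_\cS=\hc(z,\cdot)$; this function is defined up to a constant.

Fix an open set $O$ in the phase space. A class $c\in\alpha^{-1}(E)$ is \emph{admissible} if there is $\ell\in\Z^n$ such that each curve of duration $1$, calibrated by a dominated function of class $c$, lifts into $O$ and satisfies $\la\ell,\dot\gamma\ra>0$. By compactness the nearby classes in $\alpha^{-1}(E)$ are admissible with the same $\ell$.

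\begin{lem}\label{hetero}
Let $c$ be admissible. There are finitely many static classes and, modulo $2\Z^n$, finitely many heteroclinic curves. For each non-empty proper collection of static classes, some heteroclinic curve goes from a member to a non-member.
\end{lem}
\begin{proof}
The projections of the static classes to $\T^n$ are compact, and any two are equal or disjoint. So ({\bf F}) bounds their number. If there were infinitely many heteroclinic curves, infinitely many distinct orbits over $\T^n$ would be heteroclinic and calibrated by one $u_\cS$. Where two of them meet in $\T^n$, their velocities are not parallel, because they have the same energy and $\ell$ is positive on both. So they meet at most countably often. They accumulate only on the Aubry set. Hence any finite number of them are independent, contrary to ({\bf F}).

The last assertion is due to Contreras and Paternain \cite{CP}; here is a proof. Choose a member $\cS$ and a non-member $\cS'$ such that $Y=Y(\cS,\cS')$ contains as few static classes as possible. If it contained a third class $\cS''$, then $Y(\cS,\cS'')$ and $Y(\cS'',\cS')$ would be subsets of $Y$ omitting $\cS'$ and $\cS$ respectively, contrary to the choice. Geodesics which realize $\hc(z,z')$ in the limit cross the boundary of a small neighborhood of $\cS$. This gives a minimum point of $u_\cS+\hc(\cdot,z')$ outside $\cA(c)$. The calibrated curve through it lies in $Y$, so it joins $\cS$ and $\cS'$. It starts at $\cS$, since otherwise calibration by $u_\cS$ would give $\hc(z',z)=-\hc(z,z')$.
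\end{proof}

\subsection{Fronts and windows}
Let $\cG\subset H^{-1}(E)$ be a set such that each orbit segment in $O$ which starts in $\cG$ also ends in $\cG$.

\begin{defi}
A dominated function is a \emph{front} at $y$ if it has a calibrated curve of duration $1$ ending at $y$, whose lift to the phase space ends in $\cG$. A function is \emph{reached} on an open set $\Omega\subset\R^n$ if on each compact $K\subset\Omega$ it is a uniform limit of dominated functions which are fronts at all points of $K$. A class $c$ is \emph{reached} if some backward solution of class $c$ is reached on $\R^n$.
\end{defi}

The approximating fronts are not required to be periodic. Being reached is preserved by adding constants and by locally uniform limits. In particular, \emph{the set of reached classes is closed}.

A \emph{window} for $c$ consists of three objects:
\begin{itemize}
\item a function $\Theta\in C^1(\R^n)$ with $2\Z^n$-periodic differential, whose derivative along the curves of $\cN(c)$ is positive;
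\item a non-empty closed subset $W$ of a level set $\Sigma$ of $\Theta$;
\item a subgroup $\Gamma\subset2\Z^n$ which preserves $W$, with $W/\Gamma$ compact.
\end{itemize}
The interior of $W$ is taken relative to $\Sigma$. A window for $c$ is also a window for the nearby classes. Time averages along long geodesics with bounded defect accumulate on $c$-minimal measures, and these are supported in the Ma\~n\'e set. Therefore
\begin{equation}\label{coercive}
|y_i-x_i|\to\infty,\quad\sup_i\big(\Phi(x_i,y_i)-\la c,y_i-x_i\ra\big)<\infty\quad\Longrightarrow\quad\Theta(y_i)-\Theta(x_i)\to+\infty .
\end{equation}

\begin{lem}\label{window}
Let $(\Theta,W,\Gamma)$ be a window for an admissible class $c$. Let $u$ be a backward solution of any class, reached on a neighborhood of $W$, such that $u-\la c,x\ra$ is $\Gamma$-periodic. Define a backward solution of class $c$ by
\begin{equation}\label{v}
v(y)=\min_{x\in W}\big(u(x)+\hc(x,y)\big).
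\end{equation}
Let $\Omega$ be an open set such that, for each $y\in\Omega$ and each minimizer $x$ in \eqref{v},
\begin{enumerate}
\item $x$ is an interior point of $W$;
\item $\Theta$ has positive derivative at $x$ along the $u$-calibrated curves ending at $x$, and along the $-\hc(\cdot,y)$-calibrated curves starting at $x$.
\end{enumerate}
Then $v$ is reached on $\Omega$.
\end{lem}
\begin{proof}
Fix a compact $K\subset\Omega$. For $m\in2\Z^n$ put
$$
v_m(y)=\min_{x\in W}\big(u(x)+\Phi(x,y+m)-\la c,m\ra\big).
$$
By \eqref{coercive} the expression in brackets tends to $+\infty$ as $x\to\infty$ in $W$, uniformly in $y\in K$. The function $\inf\{v_m:\Theta(m)\ge R\}$ is at most $v$, again by \eqref{coercive}. It tends to $v$ as $R\to\infty$, by the definition of $\hc$, since $x$ and $m$ may be translated together by $\Gamma$. All these functions are equi-Lipschitz. So there are finite sets $M_R\subset\{m:\Theta(m)\ge R\}$ such that $v^R=\min_{m\in M_R}v_m$ tends to $v$ uniformly on $K$.

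We claim that the following holds for large $R$, whenever $y\in K$ and the pair $(x,m)$ realizes $v^R(y)$. The point $x$ is interior. Each geodesic from $x$ to $y+m$ has duration greater than $1$ and lifts into $O$. The derivative of $\Theta$ at $x$ is positive along these geodesics and along the $u$-calibrated curves ending at $x$.

Indeed, take such data $x_i,y_i,m_i,\gamma_i$ with $R_i\to\infty$. Modulo $\Gamma$ we may assume that $x_i\to x$ and $y_i\to y$. Then $x$ is a minimizer in \eqref{v}, and $A(\gamma_i)-\la c,m_i\ra\to\hc(x,y)$. By the definition of the barrier, the first two thirds of $\gamma_i$ have defect tending to zero for $-\hc(\cdot,y)$. Likewise the last two thirds have defect tending to zero for $\hc(x,\cdot)$. So $\gamma_i$ lifts into $O$ for large $i$, by admissibility. The $u$-calibrated curves ending at $x_i$ extend backward indefinitely, and hence accumulate on calibrated curves ending at $x$. The claim now follows from (1) and (2).

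Fix such an $R$, and a compact $W'\subset W$ which contains in its interior all points $x$ occurring in the claim. Let $f_j$ be fronts on a compact neighborhood of $W'$ which converge to $u$ there. The dominated functions
$$
\tilde f_j(y)=\min_{m\in M_R}\min_{x\in W'}\big(f_j(x)+\Phi(x,y+m)-\la c,m\ra\big)
$$
converge to $v^R$ on $K$. It remains to show that they are fronts on $K$ for large $j$.

Let $(x,m)$ realize $\tilde f_j(y)$. Let $\gamma$ be a geodesic from $x=\gamma(0)$ to $y+m$, and let $\sigma:[-1,0]\to\R^n$ be an $f_j$-calibrated curve ending at $x$ whose lift ends in $\cG$. By the claim and compactness, for large $j$ the point $x$ is interior to $W'$, the curve $\gamma$ lifts into $O$, and $\Theta$ has positive derivative at $x$ along $\sigma$ and $\gamma$. For small $\tau>0$, a geodesic from $\sigma(-\tau)$ to $\gamma(\tau)$ must therefore meet $\Sigma$ at some $x'\in W'$. If $\sigma$ and $\gamma$ formed a corner, this geodesic would be a strict shortcut. We would then have
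$$
f_j(x')+\Phi(x',y+m)<f_j(x)+\Phi(x,y+m),
$$
which is impossible. So $\gamma$ continues the orbit $\sigma$, and its lift ends in $\cG$. Finally, $\gamma-m$ is calibrated by $\tilde f_j$.
\end{proof}

\subsection{Arnold's mechanism}
In this subsection $c$ is admissible and all windows have $\Theta=\la\ell,x\ra$. Condition (2) of Lemma \ref{window} then holds whenever the class of $u$ is admissible with the same $\ell$.

Given a backward solution $u$ of class $c$, say that $\cS'$ \emph{precedes} $\cS$ if $u(z)=u(z')+\hc(z',z)$ for $z\in\cS$, $z'\in\cS'$. This is a partial order on the static classes, and we call its minimal elements the \emph{sources} of $u$. By \eqref{rep}, $u-u_\cS$ is constant on a $2\Z^n$-invariant neighborhood of a source $\cS$. Symmetrically, each forward solution $w$ has a \emph{sink} $\cS'$, near which $w+\hc(\cdot,z')$ is constant.

\begin{lem}\label{lambda}
\begin{enumerate}
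\item If $u_\cS$ is reached on a $2\Z^n$-invariant neighborhood of $\cS$, then it is reached on $\R^n$.
\item Let $W$ be a closed disc in a level set of $\ell$. Let $u$ be a backward solution reached on $\R^n$, whose class is admissible with the same $\ell$. Let $y\in\cA(c)$, and assume that all minimizers in \eqref{v} for this $y$ are interior. If a source $\cS$ of $v$ precedes the static class of $y$, then $u_\cS$ is reached on $\R^n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\Sigma=\{\la\ell,x\ra=0\}$, which meets $\cS$, and let $\Gamma=2\Z^n\cap\Sigma$. By Lemma \ref{hetero} the set $(\cN(c)\setminus\cA(c))\cap\Sigma$ is countable. So we can choose a small $\eta>0$ such that no point of $\cN(c)\cap\Sigma$ is at distance exactly $\eta$ from $\cS$. Put $W=\{x\in\Sigma:\operatorname{dist}(x,\cS)\le\eta\}$. For every $y$, the function $u_\cS+\hc(\cdot,y)$ attains its global minimum $u_\cS(y)$ on $\cS$. Hence $v=u_\cS$ in \eqref{v}. The minimizers are global minimum points, so they lie in $\cN(c)$ and are interior. Apply Lemma \ref{window}.

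(2) Take $\Gamma=0$. Let $z\in\cS$ and let $x$ be a minimizer for $z$. Then
$$
u(x)+\hc(x,y)\le v(z)+\hc(z,y)=v(y).
$$
So $x$ is a minimizer for $y$, and it is interior. The same is then true of the minimizers for all points of an invariant neighborhood of $\cS$. By Lemma \ref{window}, $v$ is reached near $\cS$, where it equals $u_\cS$ up to a constant. Apply (1).
\end{proof}

\begin{pro}\label{arnold}
If $c$ is admissible, is reached and has at least two static classes, then all classes in $\alpha^{-1}(E)$ close to $c$ are reached.
\end{pro}
\begin{proof}
Applying Lemma \ref{lambda}(1) at a source of a reached solution, we see that some $u_\cS$ is reached on $\R^n$.

Suppose that $u_\cS$ is reached and that a heteroclinic curve goes from $\cS$ to $\cS'\ni z'$. Choose a point $x_0$ on it close to $\cS'$. By Lemma \ref{hetero} there is a small disc $W$ centered at $x_0$, in a level set of $\ell$, with $W\cap\cN(c)=\{x_0\}$. Then
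\begin{equation}\label{isolated}
x_0\text{ is the only minimum point of }u_\cS+\hc(\cdot,z')\text{ on }W.
\end{equation}
Define $v$ by \eqref{v} with $u=u_\cS$. For $z''$ in a static class other than $\cS'$,
$$
v(z'')+\hc(z'',z')-v(z')\ge\min_{x\in W}\big(\hc(x,z'')+\hc(z'',z')-\hc(x,z')\big).
$$
The right side is positive if $W$ is close enough to $\cS'$. So $\cS'$ is a source of $v$, and $u_{\cS'}$ is reached by Lemma \ref{lambda}(2). By the last assertion of Lemma \ref{hetero}, all the functions $u_\cS$ are reached.

Now let $c_i\to c$ in $\alpha^{-1}(E)$, and take $y_i\in\cA(c_i)$. Along a subsequence, and modulo constants, $-h^\infty_{c_i}(\cdot,y_i)$ converges to a forward solution $w$ of class $c$. Let $\cS'$ be a sink of $w$. Some heteroclinic curve goes from another class $\cS$ to $\cS'$. Choose $W$ as in \eqref{isolated}, so close to $\cS'$ that $w+\hc(\cdot,z')$ is constant on $W$. For large $i$ the minimum points of $u_\cS+h^\infty_{c_i}(\cdot,y_i)$ on $W$ are interior. Lemma \ref{lambda}(2), applied to the class $c_i$, shows that $c_i$ is reached. As the sequence was arbitrary, the proposition follows.
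\end{proof}

\subsection{Cohomology equivalence and chains}

\begin{pro}\label{mather}
Let $c$ be admissible and reached, with only one static class. Suppose that it has a window with $\varnothing\ne W\cap\cA(c)\subset\operatorname{int}W$. Then each $c'\in\alpha^{-1}(E)$ close to $c$ such that $c'-c$ annihilates $\Gamma$ is reached.
\end{pro}
\begin{proof}
By \eqref{rep} there are, up to constants, one backward solution $u$ and one forward solution $w$ of class $c$. The minimum set of $u-w$ is $\cA(c)$. As $c'\to c$, the functions $-h^\infty_{c'}(\cdot,y)$ tend to $w$ modulo constants, uniformly in $y$. So the minimizers of $u+h^\infty_{c'}(\cdot,y)$ on $W$ accumulate, modulo $\Gamma$, on $W\cap\cA(c)$. The calibrated curves in condition (2) of Lemma \ref{window} accumulate on curves of $\cA(c)$. Thus that lemma applies to $c'$ with $\Omega=\R^n$.
\end{proof}

\begin{defi}
A class is of \emph{type} {\rm(A)} if it has at least two static classes. It is of \emph{type} {\rm(M)} for the group $\Gamma$ if it has one static class and a window as in Proposition \ref{mather}. A connected set $\mathcal C$ of admissible classes is an \emph{elementary chain} if each $c\in\mathcal C$ is of type {\rm(A)}, or of type {\rm(M)} for a group annihilated by $\mathcal C-c$. We write $c\sim c'$ if $c$ and $c'$ are joined by finitely many consecutive elementary chains, which then form a \emph{transition chain}.
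\end{defi}

In an elementary chain the reached classes form a closed subset, and this subset is open by the two propositions. We have proved

\begin{theo}\label{chain}
If $c\sim c'$ and $c$ is reached, then $c'$ is reached.
\end{theo}

\section{Crossing the double resonance}

\subsection{The types of the classes}
We use the notation of Lemma \ref{slow}, with $P$ non-degenerate, $d\le2$ and $p_0\ne0$. To prove that a statement holds for large $j$, it suffices to show that every subsequence has a further subsequence along which it holds. So we pass to subsequences freely.

\begin{lem}\label{typeA}
Suppose that $c_j$ has the slow limit $(\Lambda,\bar c)$, where $\bar c$ is locked in the direction $\bar k$. Put $k=\pi^t\bar k$. For large $j$ the class $c_j$ is of type {\rm(A)}, and the rotation vectors of its minimal measures are orthogonal to $k$.
\end{lem}
\begin{proof}
Let $u_j$ and $\bar u$ be as in Lemma \ref{slow}. Let $\bar u_+$ be dominated at the same energy as $\bar u$, with class $\bar c+s\bar k$ on $\T^d$. The function $\psi=\bar u-\bar u_+$ is non-decreasing along $\bar u$-calibrated curves, and
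$$
\psi(x+m)=\psi(x)-s\la\bar k,m\ra,\qquad m\in\Z^d.
$$
Call a number critical if $\psi$ is identically equal to it on some complete $\bar u$-calibrated curve. Curves whose critical values differ modulo $s$ have disjoint closures in $\T^d$. By ({\bf F}) there is a non-critical number $a$. By compactness there are $S,\eta>0$ such that each complete $\bar u$-calibrated curve with $\psi(x(0))=a$ satisfies $\psi(x(S))\ge a+\eta$.

Put $\psi_j(t)=\psi(\pi q(t/\sqrt{\epsilon_j}))$. By Lemma \ref{slow}, for large $j$ each complete $u_j$-calibrated curve $q$ has the following property:
\begin{equation}\label{barrier}
\psi_j(t_0)=a\quad\Longrightarrow\quad\psi_j>a-1\ \text{ on }[t_0,t_0+S],\qquad\psi_j(t_0+S)>a .
\end{equation}
A curve satisfying \eqref{barrier} cannot pass from $\psi>a$ to $\psi\le a-1$, as one sees by taking for $t_0$ the last previous time at which $\psi=a$. Hence its mean velocity cannot have positive product with $k$. The same holds for $-k$. This proves the assertion on rotation vectors.

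Fix a large $j$ and suppose that $c_j$ has one static class. Since $k$ is primitive, there is $m_0\in\Z^n$ with $\la k,m_0\ra=1$. For $z\in\cA(c_j)$, the points $z$ and $z+m_0$ are in the same static class. So there are arbitrarily long geodesics from $z$ to $z+m_0+2\Z^n$ with arbitrarily small defect for $u_j$. They are closed in $\T^n$, and their homology has odd, hence non-zero, product with $k$. By compactness their periodic extensions satisfy \eqref{barrier}, and its analogue for $-k$, once the defect is small enough. This is a contradiction.
\end{proof}

\begin{lem}\label{typeM}
Suppose that $c_j$ has the slow limit $(\Lambda,\bar c)$, where $d=2$, $\bar c$ is broken and $e=\bar\alpha(\bar c)>0$. For large $j$ the class $c_j$ is of type {\rm(A)}, or of type {\rm(M)} for $\Gamma=2\Z^n\cap\ker\pi$.
\end{lem}
\begin{proof}
Assume that each $c_j$ has one static class, so that $\cN(c_j)=\cA(c_j)$. We may assume that $\pi\cA(c_j)$ converges to a closed periodic set $X$ in the Hausdorff sense. By Lemma \ref{slow}, $X$ is a union of complete $\bar u$-calibrated curves, each of which is a limit of projected curves of $\cA(c_j)$. Since $\bar c$ is broken, $X\ne\R^2$.

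Along these curves $\bar u$ has derivative $2(e+Z)>0$, and $\bar u$ is uniformly differentiable on $X$. Mollify $\bar u$ and add a small linear function. We obtain a smooth function $\bar\Theta$ of non-zero rational class whose derivative along the curves of $X$ is positive. Its regular level sets project to unions of closed curves in $\T^2$.

Take $x_0\in\partial X$. Take a nearby point $x_1\notin X$ at which $\bar\Theta$ has a regular value. The level curve through $x_1$ is crossed near $x_0$ by the calibrated curve through $x_0$. Remove a small open arc around $x_1$ from the corresponding closed curve in $\T^2$, and lift the rest to a compact arc $\bar W\subset\R^2$. Its ends are outside $X$, and a curve of $X$ crosses its interior transversally. Put $\Theta=\bar\Theta\circ\pi$ and $W=\pi^{-1}(\bar W)$. By the $C^1$ convergence in Lemma \ref{slow}, for large $j$ the triple $(\Theta,W,\Gamma)$ is a window for $c_j$, and $\varnothing\ne W\cap\cA(c_j)\subset\operatorname{int}W$.
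\end{proof}

\begin{lem}\label{high}
Let $d=2$ and let $g\in\Z^2$ be primitive. For large $t$ the class $t\bar Q^{-1}g$ belongs to $\E_g(e)$ for some $e>0$.
\end{lem}
\begin{proof}
Rescaling $y$ by $t$ turns $G$ into $\frac12\la\bar Qy,y\ra-t^{-2}Z$, and turns the class into $\bar Q^{-1}g$. We regard this as a nearly integrable system with $\epsilon=t^{-2}$. The slow limit is $(\Z\bar k,0)$, where $\bar k$ is primitive and orthogonal to $g$. The averaged potential is a rank one average of $P$, so $0$ is locked by \eqref{center}. By Lemmas \ref{typeA} and \ref{apriori}, the rotation vectors are orthogonal to $\bar k$ and close to $g$. So they are positive multiples of $g$. They are also subgradients of the $\alpha$-function, and the lemma follows.
\end{proof}

\subsection{The chain near a resonant point}
Let $P$ be non-degenerate. Let $H_j=h+\epsilon_jP_j$ satisfy ({\bf F}) at energy $E_j$, where
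\begin{equation}\label{sequence}
0<\epsilon_j\to0,\qquad P_j\to P\ \text{ in }C^2,\qquad E_j\to E\in[E_1,E_2].
\end{equation}
The convex functions $\alpha_j$ tend to $h$, so their subgradients tend to $\partial h$. Hence, for large $j$, $\alpha_j$ is strictly increasing near $h^{-1}(E)$ along the curves on which $\partial h$ has a fixed direction. Consequently there is a unique $c_j(\omega)\in\alpha_j^{-1}(E_j)$ at which $\partial h$ has the direction $\omega$. It is continuous in $\omega$ and tends to $p_E(\omega)$. We call $\omega$ the direction of this class. The \emph{multiplicity} of $\omega$ is the rank of the lattice $\{k\in\Z^n:\la k,\omega\ra=0\}$.

\begin{pro}\label{local}
Let $\omega_0$ have multiplicity $1$ or $2$, and let $k$ be a primitive vector in its lattice $\Lambda$. Let $O$ be an open set containing $\{p_E(\omega_0)\}\times\T^n$. For each $\omega\in k^\perp$ in some neighborhood of $\omega_0$, one has $c_j(\omega)\sim c_j(\omega_0)$ for all large $j$.
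\end{pro}
\begin{proof}
Put $p_0=p_E(\omega_0)$. By Lemma \ref{apriori}, for large $j$ all classes with direction in a small neighborhood of $\omega_0$ are admissible. Only such classes will be used.

\emph{Step 1: the single resonance.} There are $\eta,R>0$ such that, for large $j$, a class $c\in\alpha_j^{-1}(E_j)$ with direction $\eta$-close to $\omega_0$ is of type (A) if it satisfies one of the conditions
\begin{gather}
|\pi\partial h(c)|\le\eta\sqrt{\epsilon_j},\label{S1}\\
|\la k,\partial h(c)\ra|\le\eta\sqrt{\epsilon_j}\quad\text{and}\quad|\pi\partial h(c)|\ge R\sqrt{\epsilon_j}.\label{S2}
\end{gather}
Otherwise, letting $\eta\to0$ and $R\to\infty$, we would find a sequence of classes not of type (A) with slow limit $(\Lambda,0)$ or $(\Z k,0)$. This contradicts \eqref{center} and Lemma \ref{typeA}.

If $\omega\in\Lambda^\perp$, the great arc from $\omega$ to $\omega_0$ satisfies \eqref{S1} and gives an elementary chain. This settles the case of multiplicity $1$. From now on $\Lambda$ has rank $2$ and $\omega\notin\Lambda^\perp$.

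\emph{Step 2: a plane of classes.} For $\bar c$ in a large disc of $\R^2$ and large $j$, there is a unique bounded number $t_j(\bar c)$ such that
$$
c_j[\bar c]:=p_{E_j}(\omega_0)+\sqrt{\epsilon_j}\,\pi^t\bar c-\epsilon_jt_j(\bar c)\,\omega_0\in\alpha_j^{-1}(E_j).
$$
The function $t_j$ is convex, because $\{\alpha_j\le E_j\}$ is convex. If $\bar c_j\to\bar c$, then $c_j[\bar c_j]$ has the slow limit $(\Lambda,\bar c)$. By \eqref{level} and Taylor's formula,
$$
\bar\alpha_j:=|\partial h(p_0)|\,t_j-\max[P]\to\bar\alpha
$$
locally uniformly. On a level set of $\bar\alpha_j$, the differences of the classes $c_j[\bar c]$ annihilate $\ker\pi$. Call $\bar c$ and $\bar c'$ \emph{equivalent} if $c_j[\bar c]\sim c_j[\bar c']$ for large $j$.

By Lemma \ref{typeA}, each locked class $b$ lies in an open disc $U_b$ such that $c_j[U_b]$ consists of classes of type (A) for large $j$. In particular all points of $U_b$ are equivalent. By \eqref{center}, all points of $\operatorname{int}\F_0$ are equivalent to $0$. Moreover $c_j[0]\sim c_j(\omega_0)$, because the great arc between their directions satisfies \eqref{S1}.

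\emph{Step 3: from a channel to the flat.} Let $g$ be primitive. We show that each point of $\E_g(e)$, $e>0$, is equivalent to $0$.

Fix $e_0\ge0$. Take $g'$ from Theorem \ref{edge} and an interior point $b$ of $\E_{g'}(e_0)$. By the same theorem, the arc $\E_g(e_0)\cup\E_{g'}(e_0)$ consists of broken classes. The curves $\partial\F_e$ are graphs in polar coordinates and depend continuously on $e\ge0$. The faces $\E_g(e)$ are upper semi-continuous in $e$. Hence there are a closed sector $\Delta$ with vertex $0$ and a neighborhood $J$ of $e_0$ in $[0,\infty)$ with the following property. For $e\in J$, the arc $\Delta\cap\partial\F_e$ consists of broken classes, contains $\E_g(e)$ and meets $U_b$.

Let $0<e\in J$ and $\bar c\in\E_g(e)$. The arcs $\Delta\cap\{\bar\alpha_j=\bar\alpha_j(\bar c)\}$ contain $\bar c$ and converge to $\Delta\cap\partial\F_e$. For large $j$ they meet $U_b$, and by Lemma \ref{typeM} their images under $c_j[\,\cdot\,]$ are elementary chains. So $\bar c$ is equivalent to $b$.

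As $[0,\infty)$ is connected, all points of $\bigcup_{e>0}\E_g(e)$ are equivalent to the point $b$ chosen for $e_0=0$. The disc $U_b$ around this point meets $\operatorname{int}\F_0$, so $b$ is equivalent to $0$.

\emph{Step 4: conclusion.} Write $k=\pi^t\bar k$. The vector $\pi\omega$ is non-zero and orthogonal to $\bar k$, so it is a positive multiple of a primitive $g$. Fix a large $t$ and put $\bar c=t\bar Q^{-1}g$. By Lemma \ref{high} and Steps 2 and 3, $c_j[\bar c]\sim c_j(\omega_0)$ for large $j$. Also
$$
\pi\partial h(c_j[\bar c])=\sqrt{\epsilon_j}\,(tg+o(1)).
$$
If $t$ is large enough, the great arc from the direction of $c_j[\bar c]$ to $\omega$ therefore satisfies \eqref{S2} for large $j$. Hence $c_j(\omega)\sim c_j[\bar c]$.
\end{proof}

\subsection{Diffusion path}

\begin{theo}\label{deterministic}
Let $P$ be non-degenerate, $\omega$ a continuous path and $\delta>0$. There are a $C^2$ neighborhood $\mathcal U$ of $P$ and $\epsilon_0>0$ with the following property. If $P'\in\mathcal U$, $0<\epsilon\le\epsilon_0$, $E\in[E_1,E_2]$ and $h+\epsilon P'$ satisfies {\rm({\bf F})} at energy $E$, then it $\delta$-shadows $\omega$ at this energy.
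\end{theo}
\begin{proof}
Otherwise there is a sequence of counterexamples as in \eqref{sequence}.

Approximate $\omega$ by a spherical polygon whose vertices have rational directions. Since $n\ge3$, its $i$-th side lies in a hyperplane $k_i^\perp$ with $k_i\in\Z^n$ primitive. Move each vertex to a nearby generic point of $k_i^\perp\cap k_{i+1}^\perp$ (of $k_i^\perp$, for an end point). It then has multiplicity at most $2$. The points of $k_i^\perp$ with multiplicity at least $3$ lie in countably many subspaces of codimension $2$ in $k_i^\perp$. We avoid them by breaking the $i$-th side at a nearby generic point of $k_i^\perp$. Thus it suffices to shadow, with any given accuracy $\delta'$, a polygon $\omega$ whose sides are resonant and whose points have multiplicity at most $2$.

Choose $0=s_0<\dots<s_M=1$ such that $p_E(\omega([s_{i-1},s_i]))$ lies in an open ball $B_i$ of diameter $\delta'/2$. Put $O_i=B_i\times\T^n$. By Proposition \ref{local} and the connectedness of $[s_{i-1},s_i]$, for large $j$ we have
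$$
c_j(\omega(s_{i-1}))\sim c_j(\omega(s_i))\quad\text{with respect to }O_i .
$$
Fix such a $j$. Let $\cG_i$ be the set of end points of orbit segments in $H_j^{-1}(E_j)$ made of consecutive non-trivial pieces lying in $O_1,\dots,O_i$. An orbit segment in $O_i$ which starts in $\cG_i$ ends in $\cG_i$. Also $\cG_i\cap O_{i+1}\subset\cG_{i+1}$.

By admissibility, a backward solution of class $c_j(\omega(0))$ is a front for $\cG_1$ at every point. If $c_j(\omega(s_{i-1}))$ is reached for $\cG_i$, then so is $c_j(\omega(s_i))$, by Theorem \ref{chain}. The calibrated curves of the approximating fronts accumulate on calibrated curves of class $c_j(\omega(s_i))$, which lift into $O_{i+1}$. So this class is reached for $\cG_{i+1}$ as well. By induction $\cG_M\ne\varnothing$. Hence $H_j$ shadows the polygon with accuracy $\delta'$ for large $j$, a contradiction.
\end{proof}

If the given path lies in a resonance $k^\perp$, the polygon can be chosen in $k^\perp$. The proof then gives a transition chain along that resonance, as in \cite[Theorem 1.2]{C15}, for every small $\epsilon$ at which ({\bf F}) holds.

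\section{Genericity}

\subsection{A random potential}
In this subsection and the next, distances are measured in the maximum norm. Fix a smooth $\phi:\R^d\to[0,1]$, equal to $1$ on $[-1,1]^d$ and supported in $(-2,2)^d$. For a \emph{scale} $\rho=2^{-l}$, $l\ge3$, and $z\in\rho\Z^d/\Z^d$, define the \emph{bump} $\phi_{\rho,z}(x)=\phi((x-z)/\rho)$ on $\T^d$. Let $\mu$ be the law of
\begin{equation}\label{V}
V=\sigma\sum_\rho\rho^{r+1}\sum_z\xi_{\rho,z}\phi_{\rho,z},
\end{equation}
where $\sigma>0$ is small and the $\xi_{\rho,z}$ are independent and uniform in $[-1,1]$. The term of scale $\rho$ has $C^r$ norm $O(\sigma\rho)$. So $\mu$ is symmetric and has small compact support in $C^r$.

Fix a Lagrangian $L$, a set $\mathcal C$ of curves with bounded speed and duration, and distinct bumps $\phi_1,\dots,\phi_M$ of scale $\rho$. None of these depends on $V$. An \emph{$(a,\eta)$-tie} is a family $\gamma_0,\dots,\gamma_M\in\mathcal C$ whose actions for $L+V$ are within $\eta$ of the infimum over $\mathcal C$, and such that for $1\le i\le M$
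$$
\int\phi_i(\gamma_i)\,dt\ge a,\qquad\int\phi_i(\gamma_{i'})\,dt=0\quad\forall\ i'\ne i .
$$

\begin{lem}\label{isolation}
The probability that an $(a,\eta)$-tie exists is at most $\big(\eta/(a\sigma\rho^{r+1})\big)^M$.
\end{lem}
\begin{proof}
Condition on all coefficients except those of $\phi_1,\dots,\phi_M$, which we call $\xi_1,\dots,\xi_M$. Let $f_0$ be the infimum of the action over the curves of $\mathcal C$ on which all $\phi_i$ have zero integral. Let $f_i$ be the infimum over those on which $\phi_i$ has integral at least $a$ and the other bumps have zero integral. If one of these sets is empty, there is no tie. Otherwise $f_0$ is a constant, while $f_i$ depends only on $\xi_i$ and increases with slope at least $a\sigma\rho^{r+1}$. A tie implies $|f_i-f_0|\le\eta$ for all $i$. This confines each $\xi_i$ to a fixed interval of length $2\eta/(a\sigma\rho^{r+1})$.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}
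It suffices to treat $c$ and $E$ in compact sets. Replace $L_\lambda$ by $L_\lambda-\la c,v\ra+E$ and include $(c,E)$ in the parameter $\lambda\in\R^D$. We then have to consider $2\Z^d$-periodic functions $u$ dominated by $L_\lambda+V$. They have uniformly bounded Lipschitz constant and oscillation, and their calibrated curves have speed at most some $\kappa\ge1$. These bounds, and the constants $C$ below, are uniform in $\lambda$, in $V\in\operatorname{supp}\mu$ and in the small scale $\rho$. Put
$$
M_1=D+1,\qquad\beta=(2d+r+1)M_1+1,\qquad T=\rho^{-\beta}.
$$

\emph{Step 1. Almost surely, for all small scales $\rho$ and all $\lambda$ and $u$, among any $M_1+1$ calibrated curves of duration $T$ there are two whose images in $\T^d$ are at distance at most $3\rho$.}

Suppose that the images of $\gamma_0,\dots,\gamma_{M_1}$ are pairwise farther apart. Each $\gamma_i$ spends time at least $\rho^dT$ within distance $\rho$ of some grid point $z_i$. The other curves miss the support of $\phi_{\rho,z_i}$. Let $\mathcal C$ be the set of all curves of duration $T$ and speed at most $\kappa$. By domination all of them have action at least $-C$, while the $\gamma_i$ have action at most $C$. This remains true if $\lambda$ is replaced by the nearest point of a fixed $T^{-1}$-net. So we have a $(\rho^dT,C)$-tie.

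There are $O(T^D)$ points in the net and at most $\rho^{-dM_1}$ choices of bumps. By Lemma \ref{isolation}, the probability of failure at scale $\rho$ is at most
$$
C\,T^D\rho^{-dM_1}\big(T\rho^{d+r+1}\big)^{-M_1}=C\rho .
$$
This is summable over the scales, and the Borel--Cantelli lemma applies.

\emph{Step 2. Independent curves produce ties with arbitrarily small $\eta$.}

Put $M_2=2d+(\beta+2)D+1$ and $M=2M_1+(2^dM_1)^2(M_2+1)$. Suppose that $V$ satisfies Step 1, and that for some $\lambda$ and $u$ there are $M$ independent complete calibrated curves $\gamma_i$. Parametrize them so that $\gamma_i(0)$ is outside the closure of the other curves in $\T^d$. For a small enough scale $\rho_0$ there are bumps $\phi_i$ of that scale such that
$$
\int_{-1}^1\phi_i(\gamma_i)\,dt\ge a:=\frac{\rho_0}{\kappa},
$$
and $\operatorname{supp}\phi_i$ is at positive distance from the other curves. There are countably many choices of $(\rho_0,\phi_1,\dots,\phi_M)$. We fix one and show that it occurs with probability zero.

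For $m\in\Z^d/2\Z^d$ the function $u(\cdot+m)$ is dominated. So $u-u(\cdot+m)$ is bounded and non-decreasing along $\gamma_i$, and its increment on an interval is the defect of $\gamma_i+m$ there. Let $\rho$ be small and put $T'=CT/\rho$. By the pigeonhole principle there are intervals $J_i^-\subset[-T',-1]$ and $J_i^+\subset[1,T']$, of length $T$, on which all the translates $\gamma_i+m$ have defect at most $\rho$.

Among the pieces $\gamma_i|_{J_i^-}$ choose a maximal family whose images in $\T^d$ are pairwise more than $3\rho$ apart. By Step 1 it has at most $M_1$ members. Their translates form at most $2^dM_1$ curves in $\R^d/2\Z^d$, which we call backward \emph{hubs}. Each $\gamma_i|_{J_i^-}$ passes within $3\rho$ of one of them in $\R^d/2\Z^d$. Define forward hubs in the same way from the $J_i^+$. Discard the at most $2M_1$ indices which supply hubs. By the choice of $M$, some $M_2+1$ of the remaining indices share the same backward hub and the same forward hub. Let $x^-$ be the grid point of scale $\rho$ nearest to the start of this backward hub. Let $x^+$ be the one nearest to the end of this forward hub.

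For each of these indices $i$ we build a curve $\hat\gamma_i$ from $x^-$ to $x^+$ in $\R^d/2\Z^d$. It follows the backward hub, then a piece of $\gamma_i$ containing $\gamma_i|_{[-1,1]}$, then the forward hub. The four gaps are bridged by unit speed segments of length $O(\rho)$. The curve $\hat\gamma_i$ has duration at most $CT'$ and defect at most $C\rho$. For small $\rho$ it misses the bumps of the other $M_2$ indices, because it stays $O(\rho)$-close to $\gamma_i$ and to the hubs.

Let $\mathcal C$ be the set of all curves from $x^-$ to $x^+$ in $\R^d/2\Z^d$ with speed at most $\kappa$ and duration at most $CT'$. All of them have action at least $u(x^+)-u(x^-)$. Hence the $\hat\gamma_i$ form an $(a,C\rho)$-tie. This remains true if $\lambda$ is replaced by the nearest point of a fixed $(\rho/T')$-net.

\emph{Step 3. Counting.}

The tie in Step 2 occurs for one of $O(\rho^{-2d})$ pairs $x^\pm$, one of $O(\rho^{-(\beta+2)D})$ points of the net, and one of boundedly many sets of indices. These lists do not depend on $V$. The bumps have the fixed scale $\rho_0$. So, by Lemma \ref{isolation}, the probability of such a tie is at most
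$$
C(\rho_0)\,\rho^{-2d-(\beta+2)D}\rho^{M_2}=C(\rho_0)\,\rho .
$$
An independent family as in Step 2 produces ties for all small $\rho$. It therefore occurs with probability zero, and Theorem \ref{finite} is proved.\qed

\subsection{Proof of Theorem \ref{main}}
First let $r<\infty$. For each primitive lattice $\Lambda$ of rank $1$ or $2$ fix a matrix $\pi_\Lambda$. For $1\le i\le N$ put
$$
V_i=V_{i,0}+\sum_\Lambda V_{i,\Lambda}\circ\pi_\Lambda .
$$
The terms are independent random potentials of the form \eqref{V}, on $\T^n$ and on $\T^{\operatorname{rank}\Lambda}$ respectively. Their amplitudes are chosen so that the series converges in $C^r$ and has arbitrarily small norm. The law of $(V_1,\dots,V_N)$ has compact support. We claim that, for any $(P_1,\dots,P_N)\in(\mathfrak X^r)^N$, the following hold almost surely:
\begin{enumerate}
\item $\sum a_i(P_i+V_i)$ is non-degenerate for all $a\in S^{N-1}$;
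\item $h+\sum\epsilon_i(P_i+V_i)$ satisfies ({\bf F}) at all energies in $[E_1,E_2]$ for all small $\epsilon\ne0$, the smallness depending only on a bound for the $C^2$ norms.
\end{enumerate}

For (2), cover the range of $\epsilon$ by countably many compact sets, on each of which some $\epsilon_i$ has a fixed sign and does not vanish. Condition on all random terms except $V_{i,0}$. After division by $|\epsilon_i|$, the Lagrangian has the form $L_\epsilon\pm V_{i,0}$, with $L_\epsilon$ Lipschitz in $\epsilon$. Theorem \ref{finite} applies. For (1), argue in the same way with the parameters $(a,p_0,\bar Q)$, conditioning on all terms except $V_{i,\Lambda}$. This term is unchanged by averaging over the fibers of $\pi_\Lambda$, and there are countably many $\Lambda$. The claim follows.

Fix a path $\omega$ and $\delta>0$. By Theorem \ref{deterministic} and the compactness of $S^{N-1}$, each $N$-tuple satisfying (1) has a bounded $C^2$-open neighborhood $\mathcal U$ and a number $\epsilon_0(\mathcal U)>0$ with the following property. For tuples in $\mathcal U$, $0<|\epsilon|\le\epsilon_0(\mathcal U)$ and $E\in[E_1,E_2]$, property ({\bf F}) implies $\delta$-shadowing. We take $\epsilon_0(\mathcal U)$ within the range of (2). Thus the conclusion of the theorem holds for every tuple satisfying (1) and (2).

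It suffices to consider a countable dense family of paths and rational $\delta$. Shadowing involves a finite orbit segment on a regular energy level. So it is an open condition on the Hamiltonian, in the $C^2$ topology, and on $E$. It follows that the set $\mathfrak P$ of tuples satisfying the conclusion is Borel, and by the claim it is prevalent.

To prove that $\mathfrak P$ is residual, let $2\le r\le\infty$ and fix $\omega$ and $\delta$ again. For each $\mathcal U$ as above and each integer $l\ge1$, let $\mathcal U_l$ be the set of tuples in $\mathcal U$ for which $\delta$-shadowing holds whenever $1/l\le|\epsilon|\le\epsilon_0(\mathcal U)$ and $E\in[E_1,E_2]$. By compactness $\mathcal U_l$ is $C^2$-open. By the claim, the union of the sets $\mathcal U$ is dense in $(\mathfrak X^r)^N$, and $\mathcal U_l$ is $C^r$-dense in $\mathcal U\cap(\mathfrak X^r)^N$. For $r=\infty$ this follows by using the claim with an arbitrarily large finite regularity and then truncating the series defining $V_i$; the truncation is allowed because the sets are $C^2$-open. Countably many of the sets $\mathcal U$ cover their union. In each of them $\bigcap_l\mathcal U_l$ is residual. Intersecting over the countably many pairs $(\omega,\delta)$ completes the proof.\qed

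\begin{proof}[Proof of Corollary \ref{dense}]
Choose finitely many non-resonant directions $\omega_i$ such that the points $p_E(\omega_i)$ are $\delta/4$-dense in $h^{-1}(E)$ for all $E\in[E_1,E_2]$. In a bounded time, each unperturbed orbit on the corresponding tori is $\delta/4$-dense in its torus. For small $\epsilon$, an orbit of $H$ which comes close enough to such a torus follows an unperturbed orbit during that time. Apply Theorem \ref{main} with $N=1$, a path through all the $\omega_i$ and a sufficiently small accuracy.
\end{proof}

\end{document}
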